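# Dynamic $k$-Nearest Neighbor Queries in Optimal Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a set of $n$ point sites in the plane under insertions and deletions, such that the $k$ sites closest to a query point in the Euclidean distance can be reported in optimal $O(\log n+k)$ worst-case time. The data structure is deterministic and has linear size. Insertions take $O(\log^{2+\varepsilon}n)$ and deletions $O(\log^{4+\varepsilon}n)$ amortized time. The best query time previously known with polylogarithmic updates was $O(\log^2n/\log\log n+k)$, even for $k=1$. The main ingredient is a method to search a sequence of convex polyhedra in $O(\log\log n)$ time each, while the query point moves down from one polyhedron to the next. The same bounds hold for dynamic halfspace range reporting in $\mathbb R^3$.

## 1 Introduction

A $k$-nearest neighbors ($k$-NN) query on a set $S$ of $n$ point sites in the plane consists of a point $q$ and an integer $k$. It asks for the $k$ sites closest to $q$, in any order. We consider the Euclidean distance and allow sites to be inserted and deleted. In the algebraic decision tree model a query needs $\Omega(\log n+k)$ time. We show that this bound can be reached with polylogarithmic update times.

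**The static problem.** Without updates, the problem is solved. The data structure of Afshani and Chan [1] has linear size and $O(\log n+k)$ query time, and Chan and Tsakalidis [8] construct it deterministically in $O(n\log n)$ time.

**Inserting sites.** The logarithmic method [3] spreads the sites over $O(\log n)$ static structures. This causes two problems: each structure needs its own point location query, and each may return $k$ candidates. De Berg and Staals [4] solved the second problem using heap selection. The first is harder, as planar point location does not admit fractional cascading in general [10]. Iacono and Nekrich [15] overcame it for $k=1$ in the insertion-only setting, with $O(\log n)$ query time and $O(\log^{1+\varepsilon}n)$ insertion time. Afshani, Nekrich, and Staals [2] showed that a fixed point can be located with respect to a path of $t$ static lower envelopes in $O((\log n+t)\log\log n)$ time.

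**Fully dynamic data structures.** Chan [5] was the first to support arbitrary insertions and deletions in polylogarithmic time. After improvements by Kaplan et al. [16] and Chan [7], insertions take $O(\log^2n)$ time, deletions $O(\log^4n)$ time, and queries $O(\log^2n+k\log n)$ time. Building on Chan [6], de Berg and Staals [4] obtained $O(\log^2n/\log\log n+k)$ query time, with $O(\log^{3+\varepsilon}n)$ insertion time, $O(\log^{5+\varepsilon}n)$ deletion time, and $O(n\log n)$ space. To our knowledge this is the fastest query time known with polylogarithmic updates.

Wang [17] recently announced trade-offs with slower queries. One of them has $O(\log^3n/\log\log n+k)$ query time, $O(\log^2n\log\log n)$ insertion time, and $O(\log^4n\log\log n)$ deletion time. The arXiv version of that paper reports an error that invalidates its primary result, an $O(\log^3n\log\log n)$ deletion time.

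**Organization and results.** We prove the following.

**Theorem 1.** *For any fixed $\varepsilon>0$, there is a deterministic, fully dynamic $k$-NN data structure of size $O(n)$ for $n$ sites in the Euclidean plane with either of the following sets of bounds. Query times are worst-case and update times are amortized.*

| | Query | Insertion | Deletion |
|---|---|---|---|
| (i) | $O(\log n+k)$ | $O(\log^{2+\varepsilon}n)$ | $O(\log^{4+\varepsilon}n)$ |
| (ii) | $O(\log n\log\log n+k)$ | $O(\log^2n)$ | $O(\log^4n)$ |

Variant (i) improves the query time, both update times, and the space of the Euclidean structure of [4]. Variant (ii) keeps the update times of Chan [7] and has faster queries for every $k$. Our arguments use convexity, so they do not improve the results of [4] for general or geodesic distances.

Section 2 recalls Chan's data structure in the form we need. Section 3 presents the search technique. As in [2], we use the small complexity of an overlay of few convex polyhedra, and a hierarchy of coarser versions of these polyhedra in the style of Dobkin and Kirkpatrick [12]. The difference is that we do not locate the query point in a cell. We only keep three vertices whose triangle lies above it, and replace these vertices one at a time.

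In Section 4 we obtain $O(\log n)$ query time for $k=1$, with large polylogarithmic overheads. Here we move a sample of each substructure to the smaller ones, as in fractional cascading [9] and in [15]. In Section 5 we apply this structure to a small set of auxiliary planes, which hides the overheads and lets us handle all $k$. As in [4, 6], conflict lists are stored in secondary structures that are queried together.

## 2 Preliminaries

We work in the real RAM. The size of a data structure is the storage it uses between operations. By the standard lifting map, it suffices to maintain a set $H$ of non-vertical planes in $\mathbb R^3$ and to report the $k$ lowest planes on the vertical line through $q$. Ties are broken arbitrarily. The *level* of a point in a set of planes is the number of planes strictly below it.

We may assume that $q$ lies in a fixed triangle $\Delta$. Indeed, the map $(x,y,z)\mapsto(x,y,z)/(1+x+y)$ sends the quadrant $x,y\ge0$ into a triangle, sends planes to planes, and preserves the order along vertical lines. We keep one data structure per quadrant. From now on all points lie in $Z=\Delta\times\mathbb R$.

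As usual, the input planes of each data structure are put in general position by symbolic perturbation. An answer for the perturbed planes is valid for the original ones. Section 3 does not assume general position.

### 2.1 Caps and shallow cuttings

The *cap* of a finite non-empty set of planes consists of the points of $Z$ that lie on or below all of them. Its *facets* are its closed, non-vertical, two-dimensional faces. A cap is determined by the planes of its facets.

For a finite set $U\subset Z$, let $U^\downarrow$ be the set of points on or vertically below the convex hull of $U$. We use three simple facts throughout:

- A cap that contains $U$ contains $U^\downarrow$.
- A plane that passes below a point of $U^\downarrow$ passes below a point of $U$. This holds both for "strictly below" and for "on or below".
- If $p\in U^\downarrow$, then $p\in W^\downarrow$ for some $W\subseteq U$ with $|W|\le3$, by Carathéodory's theorem.

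A *downward cell* is a tetrahedron with a vertex at $(0,0,-\infty)$, or all of $\mathbb R^3$. Its *conflict list* is the set of planes that meet it.

**Lemma 2 (Chan [7, Lemma 4.1]).** *There are constants $\beta>1$ and $c,c'\ge1$ with the following property. Let $F$ be a set of at most $m$ planes and let $k\in[1,m]$. Suppose we are given at most $c'm/(\beta k)$ downward cells with their conflict lists, each of size at most $c\beta k$. In $O(m+(m/k)\log(m/k))$ time we can compute at most $c'm/k$ downward cells with their conflict lists, each of size at most $ck$, that cover every point that has level at most $k$ and is covered by the given cells.*

A *prism* is the intersection of a downward cell with $Z$. It is either a *column*, which is unbounded from above and meets every plane, or it equals $U^\downarrow$ for its set $U$ of $O(1)$ vertices.

**Lemma 3.** *Let $\Gamma$ be a set of $s$ prisms, none of them a column, that covers all sufficiently low points of $Z$. Let $W$ be the set of their vertices. The* roof *$W^\downarrow$ is a cap with $O(s)$ facets that contains all prisms. After $O(s\log s)$ preprocessing, given $q\in\Delta$ we can find three prisms in $O(\log s)$ time, such that every plane on or below a point of the roof over $q$ meets one of them.*

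*Proof.* Triangulate the upper hull of $W$ and store its projection for point location. For each corner of the triangle over $q$, return a prism that has this corner as a vertex. ∎

**Lemma 4.** *The following results are known, and all algorithms are deterministic.*

1. *[1, 8] In $O(m\log m)$ time we can store $m$ planes in $O(m)$ space, such that the $k$ lowest planes at a query point can be found in $O(\log m+k)$ time. By doubling $k$, and by duality, we can also report the planes below a point, or the points above a plane, in $O(\log m)$ time plus the output size.*
2. *[8] Given $m$ planes and $r\ge1$, we can compute an $r$-*net *in $O(m\log m)$ time. This is a subset of $O(m/r)$ planes such that every point of level greater than $r$ is strictly above one of them.*
3. *[11] Halfspaces cut off $O(mr^2)$ different subsets of size at most $r$ from a set of $m$ points in $\mathbb R^3$.*
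4. *[4, Section 3], using [14]. Suppose each of $s$ disjoint sets can report its $k'$ lowest elements at $q$ in $O(Q+k')$ time, for any $k'$. Then the $k$ lowest elements of their union can be found in $O(sQ+k)$ time.*

We also use $O(\log m)$ time ray shooting in a cap with $m$ facets [12], and $O(\log m)$ time point location in an arrangement of $m$ lines or planes after $m^{O(1)}$ preprocessing [13].

### 2.2 Chan's dynamic data structure

The construction in this subsection is due to Chan [5, 7] and Kaplan et al. [16]. We give the proofs because we need a version whose cuttings stop at an arbitrary level $K$.

Let $n$ be an upper bound on $|H|$, and let $b\ge2$ and $K\ge1$ be parameters. Set $n_i=8cKb^i$, and let $t=O(\log_bn)$ be the smallest positive integer with $n_t\ge n$. We maintain sets
$$H_0\subseteq H_1\subseteq\dots\subseteq H_t=H,\qquad |H_i|\le n_i .$$
We call $H_0$ the *buffer*. The planes in $H_i\setminus H_{i-1}$ are *live* in *tower* $i$.

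**Building a tower.** Tower $i$ is built on the current set $F=H_i$. It *evicts* some planes, and these form the new set $H_{i-1}$. Let $m=|F|$. If $m\le cK$, all planes are evicted and the tower is *empty*.

Otherwise, let $k_j=\beta^jK$, and let $\ell$ be the smallest index with $k_\ell\ge m$. Start with $\Gamma_\ell=\{\mathbb R^3\}$ and $F_\ell=F$. For $j=\ell-1,\dots,0$, apply Lemma 2 to $F_{j+1}$ and $\Gamma_{j+1}$, with parameter $k_j$ and size bound $k_\ell$, to obtain $\Gamma_j$. Then obtain $F_j$ from $F_{j+1}$ by evicting the planes that meet more than $D$ cells of $\Gamma_j,\dots,\Gamma_\ell$.

The computed conflict lists have total size $O(m\log n)$. Hence, for a suitable $D=\Theta(b\log n)$, at most $n_i/(8b)$ planes are evicted. Let $L=F_0$. The sets $F_j$ and $L$ do not change until the tower is rebuilt. After intersecting all cells with $Z$, we have:

- **(P1)** $\Gamma_j$ has $O(m/k_j)$ prisms, each meeting at most $ck_j$ planes of $F_j$.
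- **(P2)** A point that is covered by $\Gamma_{j+1}$ and has level at most $k_j$ in $F_{j+1}$ is covered by $\Gamma_j$.
- **(P3)** A plane of $F_j$ meets at most $D$ prisms of $\Gamma_j,\dots,\Gamma_\ell$.

If $|L|\le cK$, we evict $L$ as well and the tower is empty. In Sections 4 and 5 we evict up to $n_i/(4b)$ further planes of $L$. Since $cK\le n_i/(8b)$, in all cases $|H_{i-1}|\le n_i/(2b)=n_{i-1}/2$ afterwards.

When $|L|>ck_j$, the set $\Gamma_j$ has no columns, and we store its roof $R_j$. In particular, every non-empty tower has a roof $R_0$. We discard the conflict lists. Instead, we store $L$ and the vertices of each $\Gamma_j$ as in Lemma 4(1), a list of the columns, and for each plane of $F$ the smallest $j$ for which it is in $F_j$. The tower has size $O(m)$ and is built in $O(m\log n)$ time.

**Updates.** A *move* puts a plane in the buffer, and thus in all sets $H_i$. An insertion is a single move.

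To delete a plane $h$, we remove it from all sets $H_i$. Each prism $\nabla\in\Gamma_j$ with $j\ge1$ counts the deleted planes of $F_j$ that meet it, and we update these counters in all towers. When the counter of $\nabla$ reaches $k_{j-1}/2$, we *purge* $\nabla$: we move all planes that meet $\nabla$ and are live in its tower.

At the end of an update we find the largest $i$, if any, with $|H_{i-1}|>n_{i-1}$. We then rebuild towers $i,i-1,\dots,1$, in that order. Note that as long as tower $i$ is not rebuilt, the undeleted planes of $F$ stay in $H_i$, and undeleted planes that were evicted or moved stay in $H_{i-1}$.

**Lemma 5.** *Let $0\le j\le\ell$, and let $p$ have level at most $k_j/2$ in $H_i$. If a live plane $h$ of tower $i$ passes on or below $p$, then $p$ is covered by $\Gamma_j$.*

*Proof.* Suppose not. Let $j'>j$ be the smallest index for which a prism $\nabla\in\Gamma_{j'}$ contains $p$. By (P2), more than $k_{j'-1}$ planes of $F_{j'}$ pass below $p$, and they all meet $\nabla$. At most $k_j/2\le k_{j'-1}/2$ of them are undeleted. So $\nabla$ has been purged. As $h$ meets $\nabla$, it is not live, a contradiction. ∎

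**Lemma 6.** *The towers have total size $O(n)$. Suppose tower $i$, including any attached data, is built in $O(n_iT)$ time, with $T\ge\log n$. Then a move takes $O(btT)$ amortized time. A deletion causes $O(tD)$ amortized moves, and takes $O(tD\log n)$ further amortized time.*

*Proof.* The size is $O(\sum_i\min(n_i,n))=O(n)$. A rebuild starting at tower $i$ takes $O(n_iT)$ time. More than $n_{i-1}/2$ moves took place since tower $i$ was last built, so we charge $O(bT)$ to each. A move is charged at most once for each $i$.

By (P3), a deletion increments at most $D$ counters per tower. We find them in $O(\log^2n+D)$ time, by reporting the vertices on or above $h$ in each $\Gamma_j$ with $h\in F_j$. A purge in $\Gamma_j$ follows $\Omega(k_j)$ increments. It moves $O(k_j)$ planes, which are found in $O(\log n+k_j)$ time by querying $L$ with the vertices of the prism (for a column, we scan $L$). ∎

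The following consequence is useful for sets of polylogarithmic size.

**Lemma 7.** *For any fixed $\delta>0$, a set of at most $N$ planes can be maintained in $O(N)$ space with $O(N^\delta)$ amortized update time, such that the $k$ lowest planes at $q$ can be reported in $O(\log N+k)$ time.*

*Proof.* Take $K=1$ and $b=\Theta(N^{\delta/3})$. Then $t=O(1)$, the buffer has constant size, and Lemma 6 gives the update time. For a query, let $j$ be the smallest index with $k_j\ge2k$. Let $h$ be one of the $k$ lowest planes, and suppose it is live in some tower. By Lemma 5 and (P1), at most $ck_j$ planes of $L$ pass on or below the point of $h$ over $q$; this is trivial if $j>\ell$. So we fetch the $ck_j=O(k)$ lowest planes of $L$ in each tower, keep the live ones, add the buffer, and select the $k$ lowest. ∎

In the rest of the paper we rebuild everything whenever $|H|$ has doubled or halved, so that $n/4\le|H|\le n$. This does not affect the amortized bounds. We assume that $n$ exceeds a suitable constant.

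## 3 Searching multiple caps simultaneously

For a family $\mathcal A$ of caps, let $V(\mathcal A)$ be the set of vertices of all intersections of one, two, or three of its caps. A vertex is determined by three constraints. Hence $V(\mathcal A)$ contains the vertices of the intersection of *any* non-empty subfamily.

A *certificate* for a point $p$ is a set $U\subseteq V(\mathcal A)$ of at most three points such that

- $p\in U^\downarrow$, and
- every cap of $\mathcal A$ that contains $p$ contains $U$.

If no cap contains $p$, the empty set is also a certificate. Thus, a cap of $\mathcal A$ contains $p$ if and only if $U$ is non-empty and lies in that cap. The triangle spanned by $U$ need not belong to any precomputed subdivision.

**Theorem 8.** *Let $2\le b\le\log n$ and $t=O(\log_bn)$. For each $i\in\{1,\dots,t\}$, suppose we are given at most two caps with at most $s_i=b^i\log^2n$ facets each. There is a data structure with stages $1,\dots,t$, in which stage $i$ stores a family $\mathcal A_i$ that includes the caps given for $i$, such that:*

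*(a) Stage $i$ is built from its given caps and stage $i+1$ in $b^i\log^{O(1)}n$ time and space, without changing the later stages. The exponent is an absolute constant.*

*(b) A certificate in $\mathcal A_1$ for any point can be found in $O(t\log\log n)$ time.*

*(c) Each cap in $\mathcal A_i$ has at most $b^{i-1}$* heavy *facets. Given any other facet and a point on it, a certificate in $\mathcal A_i$ for this point can be found in $O(\log\log n)$ time.*

*(d) Given a point and a certificate for it in $\mathcal A_i$, a certificate for it in $\mathcal A_{i+1}$ can be found in $O(\log\log n)$ time.*

*Proof.* We define the families first, and then describe the three operations.

**The families.** The family $\mathcal A_i$ consists of the caps given for $i$, and a *coarsening* $P^+\supseteq P$ of each $P\in\mathcal A_{i+1}$, where $\mathcal A_{t+1}=\emptyset$. So $|\mathcal A_i|\le2t$. We maintain that every cap in $\mathcal A_i$ has at most $s_i$ facets. Then $V_i=V(\mathcal A_i)$ has $O(t^3s_i)$ points, and we compute it by intersecting all triples of caps.

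A facet of a cap in $\mathcal A_i$ is *heavy* if it contains more than $\log^7n$ points of $V_i$, and *light* otherwise. A point that is not a vertex of a cap $P$ lies on at most two facets of $P$, and $P$ has $O(s_i)$ vertex-facet incidences. The number of heavy facets of $P$ is therefore
$$O(t^3s_i/\log^7n)=O(b^i/\log^2n)\le b^{i-1}.$$

For $P\in\mathcal A_{i+1}$, let $P^+$ be the cap of the following facet planes of $P$: those of the heavy facets, a $(\log^2n)$-net of all facet planes, and one arbitrary facet plane. These are at most $b^i+O(b^{i+1})+1\le s_i$ planes. By construction:

$(\ast)$ A point of $P^+$ is strictly above the planes of at most $\log^2n$ facets of $P$, and all these facets are light.

**Computing a certificate from scratch.** Given $p$, we determine which caps of $\mathcal A_i$ contain it. If there are none, we return $\emptyset$. Otherwise let $C$ be their intersection. We can shoot a ray in $C$ in $O(t\log s_i)$ time, by shooting it in each cap.

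First we shoot upwards from $p$, and reach a point $x$ on a facet plane. Next we shoot from $x$ in both directions along a line in that plane. The line is not vertical, so both rays stop, each at a constraint that is not parallel to the line. Each endpoint thus satisfies two independent constraints with equality. From each endpoint we shoot in both directions along the line defined by these two constraints.

This gives at most four vertices of $C$ whose convex hull contains $x$. At most three of them form a certificate. The time is $O(t\log s_i)$, which for $i=1$ proves (b).

**Points on a light facet.** Let $f$ be a light facet of $P\in\mathcal A_i$, and let $w\in f$. Let $C$ be the intersection of the caps that contain $w$. Then $C\cap f$ is a bounded face of $C$. So $w$ lies in the convex hull of a set $U\subseteq C\cap f\cap V_i$ of at most three points, and $U$ is a certificate for $w$.

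Consider the arrangement, in the plane of $f$, of all lines through two points of $V_i\cap f$. This set of points includes the corners of $f$, so it is not collinear. The convex hull of any subset of it is therefore a union of relatively open faces of the arrangement. For every $P'\in\mathcal A_i$, the set $P'\cap f$ is such a convex hull, since it is empty or a face of $P\cap P'$.

It follows that the same set $U$ works for all points in the face of the arrangement that contains $w$. We compute a certificate for each face by brute force. The arrangement has polylogarithmic size, so point location takes $O(\log\log n)$ time. This proves (c).

**Advancing one vertex.** For $v\in V_i$, let $\Phi(v)$ be the set of facets $f$ of caps $P\in\mathcal A_{i+1}$ such that $v\in P^+$ and $v$ is strictly above the plane of $f$. By $(\ast)$, these are at most $2t\log^2n$ facets, all of them light. We find them using Lemma 4(1).

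Given a point $p$, walk along the segment from $p$ to $v$. Let $w_v$ be the first point that lies on a facet in $\Phi(v)$, and let $w_v=v$ if there is no such point.

**Lemma 9.** *If $v$ belongs to a certificate for $p$ in $\mathcal A_i$, then every cap $P\in\mathcal A_{i+1}$ that contains $p$ contains $w_v$.*

*Proof.* Since $p\in P\subseteq P^+$, we have $v\in P^+$. If $v\in P$, the entire segment lies in $P$. Otherwise, the segment leaves $P$ at a point on a facet $f$ whose plane is strictly below $v$. Then $f\in\Phi(v)$, so $w_v$ comes no later than this point. ∎

**Lemma 10.** *After $\log^{O(1)}n$ preprocessing for $v$, given any $p$ we can compute $w_v$ and a certificate for $w_v$ in $\mathcal A_{i+1}$ in $O(\log\log n)$ time.*

*Proof.* For $f\in\Phi(v)$, let $\varphi_f(x)$ be the signed height of a point $x$ above the plane of $f$. We have $\varphi_f(v)>0$. So the segment meets this plane if and only if $\varphi_f(p)\le0$, and it then does so in the single point
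$$x_f=\frac{\varphi_f(v)\,p-\varphi_f(p)\,v}{\varphi_f(v)-\varphi_f(p)}.$$
For any affine function $\psi$, the sign of $\psi(x_f)$ equals the sign of $\varphi_f(v)\psi(p)-\varphi_f(p)\psi(v)$. This expression is affine in $p$.

Letting $\psi$ range over the edge constraints of $f$ decides whether $x_f\in f$. Taking $\psi=\varphi_{f'}$ decides the order of $x_f$ and $x_{f'}$ on the segment. A light facet has at most $\log^7n$ edges. Hence the first facet that is hit is determined by the signs of $\log^{O(1)}n$ affine functions of $p$. We store the answer for every face of their arrangement, and find it by point location.

If a facet is hit, it is light, and (c) gives a certificate for $w_v$. Otherwise $w_v=v$, and we return a certificate for $v$ that was computed from scratch during preprocessing. ∎

**Advancing a certificate.** Let $U$ be a certificate for $p$ in $\mathcal A_i$. If $U=\emptyset$, then $p$ lies in no coarsening, and we return $\emptyset$. Otherwise, for each $v\in U$ we compute $w_v$ and its certificate $U_v$. If some $U_v$ is empty, then by Lemma 9 no cap of $\mathcal A_{i+1}$ contains $p$, and we again return $\emptyset$.

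In the remaining case we claim that $p\in\{w_v:v\in U\}^\downarrow$. Write $w_v-p=\mu_v(v-p)$ with $\mu_v\in[0,1]$. The claim is clear if some $\mu_v=0$. Otherwise, as $p\in U^\downarrow$, there are convex coefficients $\alpha_v$ and a number $z\ge0$ with
$$(0,0,z)=\sum_{v\in U}\alpha_v(v-p)=\sum_{v\in U}\frac{\alpha_v}{\mu_v}(w_v-p).$$
Dividing by $\sum_v\alpha_v/\mu_v$ proves the claim.

Consequently $p\in(\bigcup_vU_v)^\downarrow$. By Lemma 9, each cap of $\mathcal A_{i+1}$ that contains $p$ contains every $w_v$, and hence every $U_v$. So among these at most nine points there are at most three that form a certificate for $p$. We find them in constant time, which proves (d).

Finally, stage $i$ handles $b^i\log^{O(1)}n$ vertices and facets, and spends polylogarithmic time on each. The data used for (d) is stored in stage $i$ and only points into stage $i+1$. This proves (a), and completes the proof of Theorem 8. ∎

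## 4 A nearest neighbor data structure

We now achieve optimal query time for $k=1$. In this section we make no attempt to save logarithmic factors in the size or the update time.

**Theorem 11.** *A set of $n$ planes can be maintained in $n\log^{O(1)}n$ space with $\log^{O(1)}n$ amortized update time, such that the lowest plane at a query point can be found in $O(\log n)$ worst-case time.*

*Proof.* We use the towers of Section 2.2 with $b=\lfloor\log n\rfloor$, and with $K$ a large constant multiple of $b$. Then $t=O(\log n/\log\log n)$, and the buffer has $O(\log n)$ planes.

**The data structure.** We make four additions.

1. A prism of $\Gamma_0$ is purged as soon as one plane of $L$ that meets it is deleted.
2. A non-empty tower $i$ gives two caps to stage $i$ of Theorem 8: its roof $R_0$, and the cap $E$ of $L$. Both have $O(n_i)=O(b^{i+1})\le s_i$ facets. An empty tower gives no caps. Stage $i$ is built whenever tower $i$ is built.
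3. The tower also evicts the planes of the heavy facets of $E$, and a $(K/2)$-net of $L$, whose planes we call *guards*. These are $b^{i-1}+O(n_i/K)\le n_i/(4b)$ planes.
4. For each $u\in V_i$ we record whether $u\in R_0$. If so, at most $3cK$ planes of $L$ pass on or below $u$, by Lemma 3 and (P1). We store the facet planes of $E$ that are strictly below $u$, with a point location structure on their lower envelope.

Tower $i$ and stage $i$ take $n_i\log^{O(1)}n$ time and space. By (P3), the first addition causes $O(tDK)$ extra moves per deletion. The size and update bounds now follow from Lemma 6.

The next lemma shows that deleted planes cannot obstruct the search in a tower that matters.

**Lemma 12.** *Let $p$ have level $0$ in $H_{i-1}$ and positive level in $H_i$. Then $p$ lies in the roof $R_0$ of tower $i$, and no deleted plane of $L$ passes on or below $p$.*

*Proof.* Consider the vertical line through $p$. Let $h$ be a lowest plane of $H_i$ on it. This plane is strictly below $p$, so it is live in tower $i$.

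Let $y$ be the lowest point on the line that is either $p$ or lies on a guard, deleted or not. Then $y$ has level at most $K/2$ in $L$ and level $0$ in $H_{i-1}$. Since $H_i\subseteq H_{i-1}\cup L$, it has level at most $K/2$ in $H_i$.

Let $x$ be the higher of $y$ and the point of $h$ on the line. Then $x$ also has level at most $K/2$ in $H_i$, and $h$ passes on or below $x$. By Lemma 5, some prism of $\Gamma_0$ contains $x$. This prism meets the live plane $h$, so it has not been purged. Hence no deleted plane of $L$ passes on or below $x$.

Suppose $y$ is strictly below $p$. Then a guard passes through $y$, and by the above it is undeleted. So it belongs to $H_{i-1}$, which contradicts that $p$ has level $0$ in $H_{i-1}$. Thus $y=p$, and therefore $x=p$. ∎

**Query algorithm.** We maintain a point $p$ over $q$. Initially $p$ lies on the lowest plane of the buffer. If the buffer is empty, we put $p$ at a height that exceeds all planes over $\Delta$; such a height is easily maintained.

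For $i=1,\dots,t$, we obtain a certificate $U$ for $p$ in $\mathcal A_i$, using Theorem 8(b) or (d). We skip tower $i$ unless it is non-empty and $\emptyset\ne U\subseteq R_0$. Otherwise, among the facet planes stored with the points of $U$, we find one that is lowest at $q$. Let $f$ be its facet. If this plane exists, is live in tower $i$, and is strictly below $p$, we lower $p$ onto it. We then replace $U$ using Theorem 8(c). In the end we report the plane on which $p$ was last placed.

**Correctness.** We show by induction that after round $i$ the point $p$ has level $0$ in $H_i$. Observe that if the tower is not skipped, every facet plane of $E$ strictly below $p$ is stored with some point of $U$.

Suppose we lower $p$. By the observation, the plane of $f$ is lowest at $q$ among all facet planes of $E$. So the new point lies on $f$. This facet is light, because its plane is live, and thus Theorem 8(c) applies. The new point has level $0$ in both $L$ and $H_{i-1}$, and hence in $H_i$.

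Conversely, suppose $p$ has positive level in $H_i$ at the start of the round. By Lemma 12, the tower is not skipped. Some plane of $L$ is strictly below $p$, so the plane of $f$ exists and is strictly below $p$ as well. It is undeleted by Lemma 12, and it is not in $H_{i-1}$. So it is live, and we do lower $p$.

**Query time.** Scanning the buffer and finding the first certificate take $O(\log n)$ time. Each round takes $O(\log\log n)$ time, for a total of $O(\log n)$. This completes the proof of Theorem 11. ∎

## 5 A $k$-nearest neighbors data structure

In this section we prove the following trade-off. Theorem 1 follows by taking $b=\lceil\log^{\varepsilon/2}n\rceil$, where we may assume $\varepsilon\le1$, and by taking $b=2$.

**Theorem 13.** *Let $2\le b\le\log n$. A set of $n$ planes can be maintained in $O(n)$ space for $k$-lowest planes queries, with the following bounds:*

| Operation | Time |
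|---|---|
| Query | $O(\log_bn\cdot\log\log n+k)$ worst-case |
| Insertion | $O(b\log_bn\cdot\log n)$ amortized |
| Deletion | $O(b^2\log_b^2n\cdot\log^2n)$ amortized |

Let $a\ge1$ be a constant that bounds the exponents in Theorems 8(a) and 11. We use the towers of Section 2.2, without the additions of Section 4. We set
$$g=\lceil\log^{a+4}n\rceil,\qquad \kappa=\lfloor g/\log^2n\rfloor,\qquad K=\Theta(bD^2g),$$
where $K$ is an even integer and its hidden constant is large enough. All three are polylogarithmic in $n$, and $\kappa\ge\log^2n$.

### 5.1 Bundles and virtual planes

**Bundles.** Consider a non-empty tower built on $m$ planes. Call two planes of $L$ *equivalent* if they meet the same prisms of $\Gamma_0,\dots,\Gamma_\ell$.

These prisms have $O(m/K)$ vertices in total. The class of a plane is determined by the set of vertices on or above it, and by (P3) this set has size $O(D)$. So by Lemma 4(3) there are only $O(mD^2/K)$ classes. We compute them in $O(m\log n)$ time, by refining a partition of $L$ with each conflict list in turn.

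We split each class into *bundles* of exactly $g$ planes, and evict the fewer than $g$ planes that remain. This evicts $O(mD^2g/K)\le n_i/(4b)$ planes, as allowed. A prism of $\Gamma_j$ meets either all planes of a bundle or none. It therefore meets at most $ck_j/g$ bundles, and it stores a list of them.

We *dissolve* a bundle, by moving all its live planes, when a prism that meets it is purged or when $\kappa$ of its planes have been deleted. Until then the bundle is *active*. The live planes of the tower are exactly the undeleted planes of its active bundles.

**Virtual planes.** For each bundle $B$, we iterate Lemma 2, without evictions, to cover the points of level at most $2\kappa$ in $B$. This gives $O(g/\kappa)$ prisms that each meet at most $2c\kappa<g$ planes. Let $G(B)$ be the set of facet planes of their roof. It has $O(\log^2n)$ planes, and the following properties hold while $B$ is active.

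- **(V1)** A point on a plane of $G(B)$ has at least $\kappa$ undeleted planes of $B$ on or below it.
- **(V2)** A point on or below all planes of $G(B)$ has at most $6c\kappa$ planes of $B$ on or below it.

For (V1), note that every point strictly above the given point is outside the roof, and so has level greater than $2\kappa$ in $B$. Fewer than $\kappa$ planes of $B$ are deleted. Property (V2) follows from Lemma 3.

Let $G$ be the union of the sets $G(B)$ over the active bundles of all towers. We store $G$ in the data structure of Theorem 11.

**Small structures.** We store each of the following sets in a *small structure*, that is, the structure of Lemma 7:

- the buffer;
- the live planes of each bundle;
- for each prism of each $\Gamma_0$, the live planes of its tower that meet it.

All these sets have size $O(K)$. For sufficiently small $\delta$, an update in a small structure takes $O(\log n)$ amortized time, and a query takes $O(\log\log n+k)$ time.

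**Searching the roofs.** Each non-empty tower $i$ gives its roof $R_0$, which has $O(n_i/K)=O(b^i)$ facets, to stage $i$ of Theorem 8. For each $u\in V_i$ we record whether $u\in R_0$. If so, we store the three prisms of $\Gamma_0$ that Lemma 3 gives for $u$.

### 5.2 Answering queries

Assume $k\le|H|$. We collect small structures that together contain the $k$ lowest planes at $q$, with each plane occurring at most nine times. We treat the copies as distinct elements, and find the $9k$ lowest using Lemma 4(4). Removing duplicates and selecting the $k$ lowest then gives the answer. For $s$ small structures this takes $O(s\log\log n+k)$ time.

**Small $k$.** Suppose $k\le\kappa$. We find the lowest plane of $G$ at $q$, and the $k$-th lowest plane of the buffer at $q$, in $O(\log n+k)$ time. Let $p$ be the lower of the two corresponding points over $q$, where a point that does not exist is at height $+\infty$.

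**Lemma 14.** *The point $p$ is finite, it has level less than $K/2$ in $H$, and at least $k$ planes of $H$ pass on or below it.*

*Proof.* Suppose at least $K/2$ planes are strictly below $p$. This includes the case that $p$ is infinite, since $|H|\ge n/4\ge K$. Let $x$ be the point over $q$ on the $(K/2)$-th lowest plane of $H$. It is strictly below $p$, it has level less than $K/2$, and at least $K/2$ planes pass on or below it. We bound the number of these planes.

Fewer than $k\le\kappa$ of them are in the buffer. If a tower has a live plane on or below $x$, then by Lemma 5 a prism of its $\Gamma_0$ contains $x$. All such live planes then belong to the at most $cK/g$ active bundles that meet this prism. Since $x$ is below all planes of $G$, each bundle contributes at most $6c\kappa$ planes, by (V2). The total is at most
$$\kappa+t\cdot\frac{cK}{g}\cdot6c\kappa=O(K/\log n)<K/2,$$
a contradiction. So $p$ is finite and has level less than $K/2$. The last claim follows from (V1) if $p$ lies on a plane of $G$, and from the definition of $p$ otherwise. ∎

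We compute certificates for $p$ in $\mathcal A_1,\dots,\mathcal A_t$ in $O(t\log\log n)$ time. Whenever the certificate $U$ in stage $i$ is non-empty and lies in the roof $R_0$ of tower $i$, we collect the small structures of the at most nine prisms stored with the points of $U$. We also collect the buffer.

Let $h$ be one of the $k$ lowest planes, and suppose it is live in tower $i$. By Lemma 14 it passes on or below $p$, and by Lemma 5 we have $p\in R_0$. So $\emptyset\ne U\subseteq R_0$. As $p\in U^\downarrow$, the plane $h$ passes on or below a point of $U$, and hence meets a collected prism.

We collect at most $9t+1$ structures. The query time is thus $O(\log n+t\log\log n+k)$, which is $O(\log_bn\cdot\log\log n+k)$ because $b\le\log n$.

**Large $k$.** Suppose $k>\kappa$. We can now afford a point location query in every tower, since $t\log n=O(k)$. Let $j$ be the smallest index with $k_j\ge2k$. We collect the buffer, and treat each non-empty tower as follows.

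- If $|L|\le ck_j$, which is possible only if $j>0$, we collect all its active bundles.
- Otherwise, we find three prisms of $\Gamma_j$ by applying Lemma 3 to $R_j$ and $q$. If $j=0$, we collect their small structures. If $j>0$, we collect the active bundles that meet them.

The point over $q$ on the $k$-th lowest plane has level less than $k\le k_j/2$. So by Lemmas 5 and 3, every live plane on or below it is in a collected structure. If $j>0$ then $k_j=O(k)$. We therefore collect $O(t+tk/g)$ structures, and the query takes
$$O\big(t\log n+(tk/g)\log\log n+k\big)=O(k)$$
time.

### 5.3 Analysis of the update time and space

**Update time.** Consider tower $i$, built on $m\le n_i$ planes. We bound the cost of its attached data over its entire lifetime.

- The bundles and virtual planes are computed in $O(m\log n)$ time.
- The small structures contain $O(m)$ entries, by (P1). Each plane keeps pointers to its entries. Each entry is inserted once, and is deleted at most once, when the plane stops being live. This takes $O(m\log n)$ time.
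- There are $O(m\log^2n/g)$ virtual planes. Each is inserted into $G$ once, and is deleted when its bundle is dissolved or the tower is rebuilt. At $O(\log^an)$ time per update, this takes $O(m)$ time.
- Stage $i$ and the prisms stored with its vertices take $O(b^i\log^{a+1}n)=O(n_i)$ time.

We charge all of this to the construction of the tower. The small structure of the buffer is brought up to date at the end of each operation, and is built anew after a rebuild. This costs $O(\log n)$ per move or deletion.

Lemma 6 thus applies with $T=\log n$. A move, and hence an insertion, takes $O(bt\log n)$ amortized time.

A deleted plane belongs to at most one active bundle. Dissolving a bundle after $\kappa$ deletions therefore adds $g/\kappa=O(\log^2n)$ amortized moves per deletion. This is within the $O(tD)=O(b\log_bn\cdot\log n)$ moves of Lemma 6. So a deletion takes
$$O(tD\cdot bt\log n)=O(b^2\log_b^2n\cdot\log^2n)$$
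amortized time.

**Space usage.** The towers and the small structures have total size $O(n)$. The lists of bundles have size $O(m\log n/g)=O(m)$ per tower. The set $G$ has $O(n\log^2n/g)$ planes, so its data structure has size $O(n\log^{a+2}n/g)=O(n)$. Finally, $b^t\le bn/K$, so the stages of Theorem 8 have total size $O(b^t\log^an)=O(n)$. This completes the proof of Theorem 13. ∎

### 5.4 Applications

Theorem 13 holds for arbitrary planes, so it also applies to $k$-farthest neighbors and, by duality, to extreme point queries on a convex hull in $\mathbb R^3$. To report all planes below a point, we query with $k=\lceil\log n\rceil$, and double $k$ until a plane above the point is returned or $H$ is exhausted. Duality and the lifting map then give the following.

**Corollary 15.** *For each of the following problems there is a deterministic, fully dynamic data structure of size $O(n)$, with $O(\log^{2+\varepsilon}n)$ amortized insertion time and $O(\log^{4+\varepsilon}n)$ amortized deletion time. Here $k$ is the size of the output.*

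| Problem | Worst-case query time |
|---|---|
| $k$ nearest or farthest neighbors in $\mathbb R^2$ | $O(\log n+k)$ |
| Disk range reporting in $\mathbb R^2$ | $O(\log n+k)$ |
| Halfspace range reporting in $\mathbb R^3$ | $O(\log n+k)$ |
| Extreme point queries in $\mathbb R^3$ | $O(\log n)$ |
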